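\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}{Conjecture}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\epsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Sp}{\mathfrak{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ZF}{Z^{\rm FF}}

\title{Super Liouville Field Theory on the complex tori\\ in the whole subcritical phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

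\begin{document}
\maketitle

\begin{abstract}
We construct the path integral of $\mathcal N=1$ super Liouville theory on the complex tori, for the four spin structures and for every background charge $Q>2$. A supersymmetric regularization is shown to converge under the Seiberg bounds, and the limit is modular covariant. The threshold is sharp: when $Q<2$ the density with respect to the free field tends to zero. No small parameter is used. Stability comes from a Gaussian domination inequality, valid at every coupling, which we deduce from supersymmetry and from the positivity of the fermion mass. For the odd spin structure we also compute the partition function and the law of the total mass, which is half-Gaussian.
\end{abstract}

\noindent{\footnotesize{\bf Key words or phrases:} super Liouville theory, complex tori, Gaussian multiplicative chaos, Pfaffian, Witten index, Gaussian domination, modular covariance.}

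\tableofcontents

\section{Introduction}
On a flat torus $\T$ with Dirac operator $D$, the $\mathcal N=1$ super Liouville action of a real field $\phi$ and a Majorana fermion $\psi$ is
\begin{equation}\label{action}
\int_\T\Big(\frac1{4\pi}|\nabla\phi|^2+\frac12\bar\psi\big(D+\mu e^{\gamma\phi}\big)\psi+\frac{\mu^2}{4\pi\gamma^2}e^{2\gamma\phi}\Big)\,dz,
\end{equation}
where $\gamma,\mu>0$. The coefficient of the last term is dictated by supersymmetry. Integrating out the fermion leaves the formal measure
\begin{equation}\label{formal}
\Pf(D+m)\,\exp\Big(-\frac1{4\pi\gamma^2}\int m^2-\frac1{4\pi}\int|\nabla\phi|^2\Big)\,D\phi,\qquad m=\mu e^{\gamma\phi}.
\end{equation}
This path integral goes back to Polyakov's 1981 paper on fermionic strings \cite{Pol}, see also \cite{DHK}. It should define a superconformal field theory with central charge $\frac32+6Q^2$, where
\[
Q=\frac1\gamma+\frac\gamma2 .
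\]
In the notation of physics, $\gamma=\sqrt2\,b$. Structure constants were obtained by bootstrap arguments in \cite{RS,Pog}, and \cite{MNT} contains a recent account.

\medskip
The bosonic theory is now well understood. It was constructed on the sphere in \cite{DKRV}, on tori by David, Rhodes and Vargas \cite{DRV} and in higher genus in \cite{GRV}, and it was solved in \cite{KRV,GKRV}. The method extends to Toda theories \cite{CRV} and to the $\mathbb H^3$ model \cite{GKR}. We know of no published construction of \eqref{formal}. The closest result is due to Jaffe, Lesniewski and Weitsman \cite{JLW}, who constructed $\mathcal N=1$ Wess--Zumino models with polynomial superpotential on a cylinder.

The obstacle is stability. In the bosonic theory the density with respect to the free field is at most $1$. In \eqref{formal} the logarithm of the Pfaffian and the potential both diverge like a power of the cutoff. The divergences cancel, but the remainder is quadratic in a multiplicative chaos and has no sign.

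\medskip
The purpose of this paper is to construct \eqref{formal} for all $\gamma\in\,]0,2-\sqrt2[$, that is for all $Q>2$ (Theorem \ref{th:main}), and to prove its modular covariance (Theorem \ref{th:mod}). We call this the subcritical phase, because for $Q<2$ the regularized density tends to zero (Theorem \ref{th:super}). For the odd spin structure, the partition function equals $1/2$ and $\int m$ is the absolute value of a Gaussian variable (Theorem \ref{th:odd}). This is the counterpart of the Gamma law of the volume in \cite{DRV}. We treat flat tori and exponential insertions only. Other surfaces, Ramond insertions and the existence of a limit when $Q\le2$ are not addressed.

The scheme is that of \cite{DRV}. The field is a constant, integrated against Lebesgue measure, plus a Gaussian Free Field with vanishing mean. Its exponential is a multiplicative chaos, and insertions are absorbed by the Girsanov transform. The new ingredient is a bound on the partition function which is uniform over \emph{all} Girsanov shifts (Theorem \ref{th:dom}). It implies that the interacting field has no more thick points than the free one, and this yields uniform integrability when $Q>2$. To prove the bound, we observe that the Witten index is here the total mass of a \emph{positive} measure, and we compare the ordinary heat trace with it path by path.

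\medskip
Several tools are borrowed. The spatial cutoff and the Hamiltonian formalism are those of \cite{JLW}, and the supercharge is Witten's \cite{Wit}. Regularized determinants are used as in Seiler's work on the Yukawa model \cite{Sei}. Deriving Gaussian domination from H\"older's inequality for traces is an idea of Fr\"ohlich, Simon and Spencer \cite{FSS}. Controlling a renormalized interaction through the bracket of a martingale is done in \cite{LRV1} for the sine-Gordon model. Exact Gaussian laws in supersymmetric models go back to Nicolai \cite{Nic}, and fractional indices are familiar in quantum mechanics \cite{AC}.

\section{Background and notations}
Let $\T=\T_\tau=\C/(\Z+\tau\Z)$, with coordinate $z=x+it$ and area $\beta={\rm Im}(\tau)$. We write $|z|$ for the distance to $0$, $\triangle=\partial_x^2+\partial_t^2$, $\|\cdot\|_p$ for $L^p$ norms, and $|m|$ for the total mass of a positive function or measure $m$.

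A spin structure is a character of the lattice with values in $\{\pm1\}$. Spinors are $\C^2$-valued functions which transform by this character. The trivial character is called \emph{odd} and the other three \emph{even}. Each character is trivial on some primitive vector. After a similarity we may therefore assume that spinors are periodic under $z\mapsto z+1$, and periodic (odd case) or antiperiodic (even case) under $z\mapsto z+\tau$. By Theorem \ref{th:mod}, the choice of the similarity does not matter.

The Dirac operator is $D=\sigma_3\partial_x+\sigma_2\partial_t$, where the $\sigma_j$ are the Pauli matrices. It is skew-adjoint and $D^2=\triangle$. Its inverse is denoted by $S$, with $S=0$ on constant spinors in the odd case.

\medskip
Fix a smooth even function $\rho:\R\to[0,1]$ with compact support and $\rho(0)=1$. For $\e\in\,]0,1]$, the cutoff is the operator $P=\rho(-i\e\partial_x)$, which acts on the variable $x$ only. For $\e=0$ we put $P=1$. Unless stated otherwise, constants $C$ may depend on $\gamma,\mu,\tau,\rho$ and the insertions, but not on $\e$.

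\medskip
We denote by $\Sp_p$ the Schatten classes and by $\det_k$ the regularized determinant, which is continuous on $\Sp_k$ (see \cite{Sim}). For $A,Y\in\Sp_2$,
\begin{equation}\label{det2}
{\det}_2\big((1+A)(1+Y)\big)={\det}_2(1+A)\,{\det}_2(1+Y)\,e^{-\Tr AY},\qquad
|{\det}_2(1+Y)|\le e^{C\|Y\|_{\Sp_{3/2}}^{3/2}}.
\end{equation}
The inequality follows from $|(1+u)e^{-u}|\le e^{C|u|^{3/2}}$ and Weyl's inequality. If $A$ is skew-adjoint, then $(1+A)^{-1}$ and $A(1+A)^{-1}$ are contractions, and
\begin{equation}\label{det4}
0<|{\det}_4(1+A)|\le1\ \ (A\in\Sp_4),\qquad |{\det}_2(1+A)|=|{\det}_4(1+A)|\,e^{\frac12\|A\|_{\Sp_2}^2}\ \ (A\in\Sp_2).
\end{equation}

\section{Green functions, Gaussian Free Field and Pfaffians}
\subsection{Green functions}
Let $G$ be the solution of $-\triangle G=2\pi(\delta_0-1/\beta)$ with vanishing mean. By \cite{DRV}, $G(z)+\ln|z|$ tends to $\Theta(\tau)=-\ln2\pi-2\ln|\eta(\tau)|$ as $z\to0$, where $\eta(\tau)$ is the Dedekind function. Set
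\[
G_{\e,r}=P^2e^{r^2\triangle}G,\qquad G_\e=G_{\e,0},\qquad S_\e=P^2S .
\]
The operator $P^2$ is the convolution in $x$ with a Schwartz function of integral $1$, rescaled by $\e$. The Cauchy transform of a Schwartz function is $O(1/(1+|z|))$. Moreover, the kernel of $S$ differs from $-DG/2\pi$ by a bounded function on the strip $|t|\le\beta/2$. Hence, for $\e,r\in[0,1]$,
\begin{equation}\label{green}
G_{\e,r}(z)=\ln\frac1{|z|+\e+r}+O(1),\quad |\nabla G_{\e,r}(z)|\le\frac C{|z|+\e+r},\quad |S_\e(z)|^2=\frac{|\nabla G_\e(z)|^2}{2\pi^2}+O\Big(\frac1{|z|}\Big),
\end{equation}
where $|S_\e(z)|$ is the Hilbert--Schmidt norm of the matrix. Consider the signed measure
\[
I_\e=\frac{P^2\delta_0}{4\pi\gamma^2}-\frac14|S_\e|^2 .
\]
The cancellation between bosons and fermions takes the following form, which is just the chain rule:
\begin{equation}\label{cancel}
e^{\gamma^2G_\e}I_\e=-\frac{\triangle e^{\gamma^2G_\e}}{8\pi^2\gamma^4}+e^{\gamma^2G_\e}j_\e,\qquad
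j_\e=\frac1{4\pi\gamma^2\beta}+\frac{|\nabla G_\e|^2}{8\pi^2}-\frac{|S_\e|^2}4=O\Big(\frac1{|z|}\Big).
\end{equation}
We call $J_\e$ the right-hand side of the first identity. If $\gamma<1$, it also makes sense for $\e=0$. By dominated convergence, $J_\e\to J_0$ in the norm of the dual of $C^1(\T)$.

\subsection{Gaussian Free Field and multiplicative chaos}
Let $X$ be the Gaussian Free Field with covariance $G$. We realize it as the value at $r=0$ of a centered Gaussian process $(X_r)_{0\le r\le1}$ with covariance $G_{0,r\vee r'}(z-z')$. This process has independent increments as $r$ decreases. Set $X_{\e,r}=PX_r$ and $X^\e=PX$. The bracket of $\int\langle f_r,dX_{\e,r}\rangle$ is at most $4\pi\int\|f_r\|_2^2\,r\,dr$.

Fix finitely many distinct points $z_i$ with real weights $\alpha_i<Q$, called insertions. Set $H=\sum_i\alpha_iG(\cdot-z_i)$, $H_{\e,r}=\sum_i\alpha_iG_{\e,r}(\cdot-z_i)$ and
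\[
M_{\e,r}=\exp\Big(h_0+\gamma X_{\e,r}+\gamma H_{\e,r}-\frac{\gamma^2}2G_{\e,r}(0)\Big),\qquad M_\e=M_{\e,0}.
\]
By default $h_0=\gamma^2\Theta(\tau)/2$. The estimates of this section hold uniformly for $h_0$ in a bounded subset of $C^1(\T)$.

For $\gamma<\sqrt2$, $M_\e$ converges weakly, in probability, to a nonzero multiplicative chaos $M$ (see \cite{RV}). Away from the $z_i$ this is the usual $L^2$ computation. Near them a first moment bound suffices, because $\gamma\alpha_i<2$.

\medskip
To measure the size of the field at each scale, put $\widetilde M_r=M_{\e,r}+r|\nabla M_{\e,r}|$ and
\[
N_0=\|\widetilde M_1\|_4^4,\qquad N_n=\int_{2^{-n}}^{2^{1-n}}\|\widetilde M_r\|_4^4\,r\,dr\quad(n\ge1).
\]

\begin{definition}{\bf (Dominated measure)}
A positive measure $\nu$ on the probability space is $C_0$-dominated if $\nu[e^L]\le C_0\,\E[e^L]$ for every $L$ in the Gaussian space generated by $(X_r)_r$.
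\end{definition}

The next lemma is the place where the assumption $Q>2$ enters.

\begin{lemma}\label{good}
Let $\gamma<2-\sqrt2$. There is $\eta\in\,]0,1[$, depending only on $\gamma$ and the $\alpha_i$, such that the event
\[
\cG_K=\{\forall n\ge0,\ N_n<K2^{-\eta n}\}
\]
satisfies $\nu(\cG_K^c)\le CC_0K^{-\eta}$ for all $K\ge1$ and every $C_0$-dominated measure $\nu$.
\end{lemma}

\noindent{\it Proof.} Let $\xi(q)=q\gamma Q-q^2\gamma^2/2-2$ and $q=\min(4,Q/\gamma)\ge1$. Then $\xi(q)>0$. Indeed $\xi(Q/\gamma)=Q^2/2-2$, and if $Q/\gamma>4$ then $\gamma^2<2/7$ and $\xi(4)=2-6\gamma^2$. We may assume that there is at least one insertion, possibly of weight $0$.

Let $\ell=2^{-n}$ and let $(x_a)_a$ be a grid of mesh $\ell$. For $|z-x_a|\le C\ell$ and $r\in[\ell,2\ell\wedge1]$, \eqref{green} gives $\widetilde M_r(z)\le CM_{\e,\ell}(x_a)\sum_Le^L$. The sum is over the four variables
\[
L=\gamma\big(X_{\e,r}(z)-X_{\e,\ell}(x_a)\big)\pm r\partial X_{\e,r}(z),\qquad\partial\in\{\partial_x,\partial_t\}.
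\]
Their variances, and their covariances with any $X_{\e,r'}(z')$, are bounded. Thus $N_n\le C\sum_au_a^4R_a$, where $u_a=\ell M_{\e,\ell}(x_a)$ and $R_a$ is $1$ plus an average of variables $e^{4L}$.

We split the grid into $O(n+1)$ classes, according to the nearest insertion $z_i$ and the dyadic number $d\in[\ell,1]$ comparable to $|x_a-z_i|+\ell$. For one class set $v=dM_{\e,d}(z_i)$ and $\Sigma=\sum_a(u_a/v)^qR_a$. Since $q\le4$ and $R_a\ge1$, we have $(\sum_au_a^4R_a)^{q/4}\le v^q\Sigma$.

The class has $O((d/\ell)^2)$ points. For each of them $H_{\e,\ell}(x_a)-H_{\e,d}(z_i)=O(1)$. The variance of $X_{\e,\ell}(x_a)-X_{\e,d}(z_i)$ and the difference $G_{\e,\ell}(0)-G_{\e,d}(0)$ both equal $\ln\frac{d+\e}{\ell+\e}+O(1)\le\ln\frac d\ell+O(1)$. Domination gives
\[
\nu[\Sigma]\le CC_0(\ell/d)^{q-2-\gamma^2q(q-1)/2}=CC_0(\ell/d)^{\xi(q)},\qquad
\nu[v^p]\le CC_0\,d^p(d+\e)^{p(\gamma(Q-\alpha_i)-1-p\gamma^2/2)}.
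\]
As $\alpha_i<Q$, the last bound is at most $CC_0d^{p\zeta}$ for all small $p>0$, with some $\zeta\in\,]0,\xi(q)]$. For small $\theta>0$, H\"older's inequality then yields $\nu[(v^q\Sigma)^\theta]\le CC_0\ell^{\theta\zeta}$. Summing over classes, we get $\nu[N_n^{\theta q/4}]\le CC_0(n+1)2^{-\theta\zeta n}$. We conclude by Markov's inequality and a sum over $n$.\qed

\medskip
We also need a small deviation bound of the kind proved in \cite{LRV2,BOW}. We include a short proof which covers our cutoff.

\begin{lemma}\label{small}
If $\gamma<1$ and there is no insertion, then $\P(|M_\e|\le y)\le C\exp(-y^{-4/\gamma^2}/C)$ for $y>0$.
\end{lemma}

\noindent{\it Proof.} We may take $h_0=0$ and $y$ small. Write $X^\e=X_{\e,r}+Y$, with $Y$ stationary and independent of $X_{\e,r}$, and let $M^Y=e^{\gamma Y-\gamma^2\E[Y^2]/2}$. On continuous functions, the map $f\mapsto\P(|e^{\gamma f}M^Y|\le y')$ is translation invariant and upper semicontinuous. It is log-concave because Gaussian measures are. Averaging translates of $f$ therefore increases it. Since $X_{\e,r}$ has vanishing mean, we obtain
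\[
\P(|M_\e|\le y)\le\P\big(|M^Y|\le Cyr^{-\gamma^2/2}\big).
\]
Now $|M^Y|$ is a convex function of $Y$ with expectation $\beta$. Its variance is largest for $\e=0$, and then equals $\beta\int(e^{\gamma^2(G-G_{0,r})}-1)\le Cr^2$. By \cite{PV}, a convex square integrable function $F$ of a Gaussian vector satisfies $\P(F\le\E F-s\sqrt{{\rm Var}F})\le e^{-s^2/C}$ for $s>1$, with an absolute constant. Choose $r$ such that $Cyr^{-\gamma^2/2}=\beta/2$.\qed

\subsection{The supersymmetric weight}
Let $\fm=\fa^*\fa$ be a bounded operator acting in the same way on both components of spinors, and assume that the skew-adjoint operator $A=\fa S\fa^*$ is Hilbert--Schmidt. In the odd case let $\Psi$ be the restriction of $\fa$ to the two-dimensional space of constant spinors. The Pfaffian of $D+\fm$, normalized by that of $D$ without its zero modes, is
\begin{equation}\label{pf}
\Pf(\fm)=|{\det}_2(1+A)|^{1/2}\,\big|\det\big(\Psi^*(1+A)^{-1}\Psi\big)\big|^{1/2}.
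\end{equation}
The second factor is omitted in the even case. In the odd case it is nonzero as soon as $\Psi$ is injective, because
\begin{equation}\label{re}
{\rm Re}\,\langle\Psi v,(1+A)^{-1}\Psi v\rangle=\|(1+A)^{-1}\Psi v\|^2 .
\end{equation}
By polar decomposition, \eqref{pf} depends on $\fa$ only through $\fm$. For a bounded function $m>0$ we define
\[
W_\e(m)=\Pf(PmP)\,\exp\Big(-\frac{\|Pm\|_2^2}{4\pi\gamma^2}\Big),\qquad V_\e(m)=\langle m,I_\e*m\rangle .
\]
Taking $\fa=\sqrt mP$ and using \eqref{det4}, we get
\begin{equation}\label{split}
W_\e(m)=e^{-V_\e(m)}\,|{\det}_4(1+A)|^{1/2}\,\big|\det\big(\Psi^*(1+A)^{-1}\Psi\big)\big|^{1/2}\le(1+|m|/\beta)\,e^{-V_\e(m)}.
\end{equation}

\begin{proposition}{\bf (Renormalized weight)}\label{weight}
Let $\gamma<2-\sqrt2$.\\
1) For $u>0$ and $K\ge1$, we have $\E[e^{-2V_\e(uM_\e)};\cG_K]\le\exp(C(1+u^4K))$.\\
2) For every $u>0$, $W_\e(uM_\e)$ converges in probability to a variable $W(uM)\in\,]0,\infty[$, which is continuous in $u$ and does not depend on $\rho$.
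\end{proposition}

\noindent{\it Proof. The quadratic term.} Let $\mathcal L_r$ be the convolution with $e^{-\gamma^2G_{\e,r}}J_\e$. We claim that
\begin{equation}\label{Lr}
\|\mathcal L_rf\|_4\le C\ln(2/r)\,\big\||f|+r|\nabla f|\big\|_4 .
\end{equation}
By \eqref{green}, $e^{\gamma^2(G_\e-G_{\e,r})(z)}\le C(1+r/|z|)^{\gamma^2}$. Split the kernel with a smooth cutoff at distance of order $r$. The outer part is bounded by $C|I_\e|$, so its total variation is $O(\ln(2/r))$. In the inner part we use \eqref{cancel} and integrate by parts once. The result is bounded by the convolution of $|f|+r|\nabla f|$ with $Cr^{\gamma^2-1}|z|^{-1-\gamma^2}1_{|z|\le r}$, a kernel of bounded mass. This proves \eqref{Lr}.

Set $V_{\e,r}=\langle M_{\e,r},\mathcal L_rM_{\e,r}\rangle$, so that $V_{\e,0}=V_\e(M_\e)$. Apart from its deterministic factors $e^{\gamma H_{\e,r}}$, the product $M_{\e,r}(z)M_{\e,r}(z')e^{-\gamma^2G_{\e,r}(z-z')}$ is an exponential martingale. Hence
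\[
dV_{\e,r}=2\gamma\big\langle M_{\e,r}\,\mathcal L_rM_{\e,r}\,,\ dX_{\e,r}+dH_{\e,r}\big\rangle .
\]
Heat kernel bounds give $\|\partial_rH_{\e,r}\|_2\le C$. By \eqref{Lr}, on $[2^{-n},2^{1-n}]$ the martingale part has bracket at most $Cn^2N_n$ and the drift has variation at most $CnN_n^{1/2}$. Also $|V_{\e,1}|\le CN_0^{1/2}$.

Stop the process as soon as one of the constraints defining $\cG_K$ fails. This has no effect on $\cG_K$. After stopping, the total bracket is at most $CK$ and the total drift at most $CK^{1/2}$, which proves 1).

Below the scale $2^{-n}$ these bounds become $CK2^{-\eta n/2}$ and $CK^{1/2}2^{-\eta n/4}$. Lemma \ref{good} with $\nu=\P$ then shows that $V_{\e,0}-V_{\e,r}\to0$ in probability as $r\to0$, uniformly in $\e$. For fixed $r>0$ we have $V_{\e,r}\to V_{0,r}$, since $J_\e\to J_0$. Therefore, in probability,
\begin{equation}\label{V}
\lim_{\e\to0}V_\e(M_\e)=\lim_{r\to0}V_{0,r}=:V .
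\end{equation}

\medskip
\noindent{\it The determinants.} Let $\Lambda=(1-\triangle)^{1/4}$ and $\mathsf B(m)=\Lambda^{-1}m\Lambda^{-1}$. We first show that $\mathsf B(M_\e)\to\mathsf B(M)$ in $\Sp_4$, in probability. Let $p_j$ be the projection on frequencies of order $2^j$. Let $\varphi_n$ be a smooth kernel at scale $\ell=2^{-n}$ whose Fourier transform equals $1$ up to frequency $C2^n$. Interpolation between $\Sp_2$ and the operator norm gives $\|p_jf\|_{\Sp_4}\le C2^{j/2}\|f\|_4$ for a multiplication operator $f$. Thus
\begin{equation}\label{blocks}
\|p_j\mathsf B(m)p_n\|_{\Sp_4}\le C\ell^{1/2}\|\varphi_n*m\|_4\qquad(j\le n).
\end{equation}
Integrate $dM_{\e,r}=\gamma M_{\e,r}(dX_{\e,r}+dH_{\e,r})$ from a scale $r_0$ down to $0$, and average over $r_0\in[\ell,2\ell]$. This splits $\ell^{1/2}\varphi_n*M_\e$ into three terms.
\begin{itemize}
\item The initial term has $L^4$ norm at most $CN_n^{1/4}$.
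\item The drift has $L^4$ norm at most $C\sum_{j\ge0}2^{-j}N_{n+j}^{1/4}$, because $\|\varphi_n\|_4\le C\ell^{-3/2}$ and $\|\partial_rH_{\e,r}\|_{4/3}\le Cr^{1/2}$.
\item The martingale has bracket at most $C\ell\int_0^{2\ell}\varphi_n^2*M_{\e,r}^2\,r\,dr$. This function has $L^2$ norm at most $C\sum_{j\ge0}2^{-j}N_{n+j}^{1/2}$.
\end{itemize}
Stopping as before and using the Burkholder--Davis--Gundy inequality, we get $\E[\ell^2\|\varphi_n*M_\e\|_4^4;\cG_K]\le CK2^{-\eta n}$. So the sum of the blocks \eqref{blocks} over $n\ge n_0$ tends to $0$ in probability as $n_0\to\infty$, uniformly in $\e$. Each block converges because $M_\e\to M$. This proves the convergence of $\mathsf B(M_\e)$.

Positive operators satisfy $\|\mathsf B^{1/2}-\mathsf B'^{1/2}\|_{\Sp_8}^2\le\|\mathsf B-\mathsf B'\|_{\Sp_4}$, see \cite{BKS}. Choose $\fa=\mathsf B(uM_\e)^{1/2}\Lambda P$ in \eqref{split}. The operators $\Lambda S_\e\Lambda$ are uniformly bounded and converge strongly. Hence $A$ converges in $\Sp_4$ to a skew-adjoint operator, and $\Psi$ converges to a map with $\Psi^*\Psi=u|M|/\beta>0$. By \eqref{det4} and \eqref{re}, both determinants have nonzero limits. Their product with $e^{-u^2V}$, as in \eqref{split}, defines $W(uM)$.\qed

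\section{Super Liouville theory on tori}
\subsection{Definition of the partition function}
The partition function of the free boson and the free fermion is
\[
\ZF(\tau)=\frac{\sqrt\beta}{2\pi}\quad\text{(odd case)},\qquad
\ZF(\tau)=\frac1{\pi\sqrt\beta}\prod_{k\ge1}|\cot\pi k\tau|^2=\frac{|\vartheta_2(0,\tau)|}{2\pi\sqrt\beta\,|\eta(\tau)|^3}\quad\text{(even case)}.
\]
Let $v_\e=G_\e(0)-\Theta(\tau)$, so that exponentials are normalized as circle averages are in \cite{DRV}. For $F$ bounded and continuous on $H^{-1}(\T)$, the regularized form of \eqref{formal} is
\begin{equation}\label{Pi}
\Pi^{(z_i,\alpha_i)_i}_{\gamma,\mu}(\tau,F,\e)=\ZF(\tau)\int_\R\E\Big[F(c+X)\prod_ie^{\alpha_i(c+X^\e(z_i))-\frac{\alpha_i^2}2v_\e}\ W_\e\big(\mu e^{\gamma(c+X^\e)-\frac{\gamma^2}2v_\e}\big)\Big]\,dc .
\end{equation}
No counterterm is added to the action. The \textbf{Seiberg bounds} are
\begin{equation}\label{seiberg}
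s:=\sum_i\alpha_i>0\qquad\text{and}\qquad\forall i,\ \alpha_i<Q .
\end{equation}

\begin{theorem}{\bf (Convergence of the partition function)}\label{th:main}
Let $0<\gamma<2-\sqrt2$ and assume \eqref{seiberg}. For every $\tau$ and every spin structure, \eqref{Pi} converges as $\e\to0$ to
\[
\Pi^{(z_i,\alpha_i)_i}_{\gamma,\mu}(\tau,F)=\ZF(\tau)\,e^{C_\tau(\mathbf z)}\int_\R e^{sc}\,\E\big[F(c+X+H)\,W(\mu e^{\gamma c}M)\big]\,dc,
\]
where $C_\tau(\mathbf z)=\sum_{i<j}\alpha_i\alpha_jG(z_i-z_j)+\frac12\Theta(\tau)\sum_i\alpha_i^2$. For $F=1$ the limit belongs to $]0,\infty[$.
\end{theorem}

The proof rests on two estimates, which are proved in Section \ref{sec:susy}. The first one holds at every coupling.

\begin{theorem}{\bf (Gaussian domination)}\label{th:dom}
Let $\gamma>0$. There is $C=C(\gamma,\tau,\rho)$ such that, for all $\e\in\,]0,1]$ and all continuous functions $h,g:\T\to\R$,
\[
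\int_{-1}^1\E\big[W_\e(m)\,e^{\langle g,Pm\rangle}\big]\,dc\le Ce^{C\|g\|_2^2},\qquad\text{where } m=e^{h+\gamma(c+X^\e)} .
\]
\end{theorem}

For $c_0\in\R$ define the measure
\[
\nu_{\e,c_0}=1_{|c-c_0|\le1}\,W_\e(m)\,dc\otimes\P,\qquad m=\mu e^{\gamma c}M_\e .
\]
By the Girsanov transform, weighting it with $e^L/\E[e^L]$ only changes the function $h$. Theorem \ref{th:dom}, with $g=0$ and $g=1$, therefore shows that
\begin{equation}\label{dom}
\nu_{\e,c_0}\text{ is $C$-dominated}\qquad\text{and}\qquad\nu_{\e,c_0}(|m|>K)\le Ce^{-K},
\end{equation}
uniformly in $\e$ and $c_0$.

\begin{proposition}{\bf (Decay in the constant mode)}\label{decay}
Let $\gamma<2-\sqrt2$ and $\alpha_i<Q$. For every $a>0$ there is $C_a$ such that $\nu_{\e,c_0}[1]\le C_ae^{-ac_0}$ for all $\e$ and all $c_0\ge0$.
\end{proposition}

\noindent{\it Proof of Theorem \ref{th:main}.} The Girsanov transform turns \eqref{Pi} into
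\[
\ZF(\tau)\,e^{C_\tau(\mathbf z)+o(1)}\int_\R e^{sc}\,\E\big[F(c+X+PH)\,W_\e(m)\big]\,dc,\qquad m=\mu e^{\gamma c}M_\e .
\]
The tails of the $c$-integral are small uniformly in $\e$. At $-\infty$ this follows from \eqref{dom} and $s>0$, and at $+\infty$ from Proposition \ref{decay}. The integrand converges in measure by Proposition \ref{weight}.

It remains to prove that $W_\e(m)$ is uniformly integrable on each set $|c-c_0|\le1$. By \eqref{dom}, Lemma \ref{good}, \eqref{split} and item 1) of Proposition \ref{weight},
\[
\nu_{\e,c_0}(W_\e>R)\le CK^{-\eta}+Ce^{-K}+\frac1R\int_{c_0-1}^{c_0+1}\E\big[W_\e^2;\cG_K,|m|\le K\big]\,dc\le CK^{-\eta}+\frac{C_{K,c_0}}R .
\]
Let $R\to\infty$ and then $K\to\infty$. For $F=1$ the limit is positive because $W>0$.\qed

\subsection{Main properties}
\begin{theorem}{\bf (KPZ scaling and modular covariance)}\label{th:mod}
Under the assumptions of Theorem \ref{th:main}:\\
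1) $\Pi^{(z_i,\alpha_i)_i}_{\gamma,\mu}(\tau,1)=\mu^{-s/\gamma}\,\Pi^{(z_i,\alpha_i)_i}_{\gamma,1}(\tau,1)$.\\
2) Suppose that $z\mapsto\lambda z$ is an isomorphism from $\T_{\tau'}$ to $\T_\tau$ which matches the spin structures. Then, with $\Delta_\alpha=\frac\alpha2(Q-\frac\alpha2)$ and $F_\lambda(\phi)=F(\phi(\lambda\,\cdot)+Q\ln|\lambda|)$,
\[
\Pi^{(z_i,\alpha_i)_i}_{\gamma,\mu}(\tau',F)=\prod_i|\lambda|^{2\Delta_{\alpha_i}}\ \Pi^{(\lambda z_i,\alpha_i)_i}_{\gamma,\mu}(\tau,F_\lambda).
\]
\end{theorem}

\noindent{\it Proof.} For 1), translate $c$. For 2), mark the objects on $\T_{\tau'}$ with a prime. We have $G'=G(\lambda\,\cdot)$ and $\Theta(\tau')=\Theta(\tau)-\ln|\lambda|$, and we may couple the fields by $X'_r=X_{|\lambda|r}(\lambda\,\cdot)$ for small $r$. Put $c'=c+Q\ln|\lambda|$. Since $\gamma Q=1+\gamma^2/2$, the masses are related by $m'=|\lambda|\,m(\lambda\,\cdot)$.

The cutoff $P$ is not covariant, but it does not appear in the limit. Indeed $J_0'=|\lambda|^2J_0(\lambda\,\cdot)$, so the second expression in \eqref{V} shows that the quadratic terms agree. For a continuous mass and $P=1$, the operators $A$ and $A'$ are unitarily equivalent, and the zero mode factor is multiplied by $|\lambda|$. This extends to $M$, because the determinants are continuous in $\mathsf B(m)\in\Sp_4$ and a similarity changes $\Lambda$ by a bounded invertible factor.

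In the odd case the factor $|\lambda|$ is cancelled by $\ZF$, as $\beta'=\beta/|\lambda|^2$. In the even case $\ZF$ is unchanged, by the classical transformation rules of $\vartheta_2$ and of the Dedekind function. Finally $e^{sc+C_\tau(\mathbf z)}$ is multiplied by $\prod_i|\lambda|^{\alpha_iQ-\alpha_i^2/2}$.\qed

\section{Supersymmetry and Gaussian domination}\label{sec:susy}
\subsection{The Feynman--Kac formula}
Let $E\subset L^2(\R/\Z)$ be the space of real trigonometric polynomials of degree at most $N$, with $N$ so large that $P$ vanishes on $E^\perp$. Write $\bar\phi$ for the mean of $\phi\in E$, $|\phi|$ for its norm, and $p$ for the projection $\phi\mapsto\bar\phi$. Choose an orthonormal basis of $E$, of size $n=2N+1$. Let $\psi_j,\chi_j$ $(1\le j\le n)$ and $\Gamma$ be anticommuting self-adjoint involutions of $\C^{2^n}$. For a real matrix $\mathsf K$ and a smooth vector field $B$ on $E$, with Jacobian $B'$, set
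\[
q(\mathsf K)=-\frac i2\sum_{j,k}\mathsf K_{kj}\psi_j\chi_k,\qquad
\cQ_B=\sum_j(-i\psi_j\partial_j+\chi_jB_j),\qquad
\mathbf H_B=\tfrac12\cQ_B^2=-\tfrac12\triangle_E+\tfrac12|B|^2+q(B').
\]
The matrix potentials below are all smooth and bounded from below. The Hamiltonians, like the $\cQ_B$, are thus essentially self-adjoint on $C_c^\infty$.

Let $\mathsf T\phi=\phi(\cdot+{\rm Re}\,\tau)$. This rotation of $E$ acts on both $\psi$ and $\chi$, and it lifts to a unitary $\widehat{\mathsf T}$ of $\C^{2^n}$. Consider a bounded path $\fm=(\fm(t))_{0\le t\le\beta}$ of nonnegative symmetric matrices, viewed also as an operator on spinors. Let $U$ be the time-ordered exponential of $-q(\partial_x+\fm(t))$ over $[0,\beta]$, and put
\[
\mathcal F_{\rm even}(\fm)=\Tr(\widehat{\mathsf T}U),\qquad\mathcal F_{\rm odd}(\fm)=\Tr(\Gamma\widehat{\mathsf T}U).
\]

\begin{lemma}\label{hill}
With $\Pf$ taken in the corresponding spin structure,
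\[
|\mathcal F_{\rm even}(\fm)|=2\prod_{k=1}^N|2\cos\pi k\tau|^2\,\Pf(\fm),\qquad
|\mathcal F_{\rm odd}(\fm)|=\beta\prod_{k=1}^N|2\sin\pi k\tau|^2\,\Pf(\fm).
\]
Both traces have constant phase on the set of paths such that $\int\langle1,\fm(t)1\rangle\,dt>0$.
\end{lemma}

\noindent{\it Proof.} The commutator with $q(\mathsf K)$ acts on the span of the $\psi_j,\chi_j$ by the matrix $\mathcal K=\big(\begin{smallmatrix}0&-i\mathsf K^T\\ i\mathsf K&0\end{smallmatrix}\big)$. Take $\mathsf K=\partial_x+\fm(t)$ and let $\cM$ be the monodromy of $\dot y=-\mathcal Ky$. The character formula for the spin representation gives
\[
\mathcal F_{\rm even}^2=\det(1+\mathsf T\cM),\qquad\mathcal F_{\rm odd}^2=-\det(1-\mathsf T\cM).
\]
These numbers are real, since conjugation by ${\rm diag}(1,i)$ makes $\mathcal K$ real.

Next, $\sigma_2(\partial_t+\mathcal K)=D+\fm$. Let $D_\theta=D+i\theta\sigma_2/\beta$ act on periodic spinors. It is unitarily equivalent to $D$ acting on spinors which gain the factor $e^{i\theta}$ under $z\mapsto z+\tau$. For $\theta\notin2\pi\Z$ we have Hill's formula
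\[
\det(e^{i\theta}-\mathsf T\cM)=\det(e^{i\theta}-\mathsf T\cM_0)\ {\det}_2(1+\fa D_\theta^{-1}\fa^*),
\]
where $\cM_0$ corresponds to $\fm=0$. To check it, replace $\fm$ by $u\fm$ with $u\in[0,1]$, and let $R_u(t,t')$ be the kernel of $(D_\theta+u\fm)^{-1}$. The logarithmic derivatives of the two sides are $\int\Tr\fm(t)R_u(t,t)\,dt$ and $\int\Tr\fm(t)(R_u-R_0)(t,t)\,dt$. They are well defined and equal, because $R_0$ and the jump of $R_u$ across the diagonal have zero trace in the spinor indices.

The eigenvalues of $\mathsf T\cM_0$ are $e^{2\pi ik\tau}$ and $e^{2\pi ik\bar\tau}$ for $|k|\le N$. Taking $\theta=\pi$ gives the even case. On constants $D_\theta^{-1}=\beta\sigma_2/(i\theta)$. Factoring out this rank two term and letting $\theta\to0$ gives the odd case. Finally, on the convex set of the statement each trace is continuous, nonzero and has a real square. So its phase is constant.\qed

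\medskip
Let $\mathcal W$ be the unnormalized Wiener measure on paths $\phi:[0,\beta]\to E$ with $\phi(0)=\mathsf T\phi(\beta)$, the endpoint being integrated against Lebesgue measure. A Gaussian computation shows that $e^{-\frac12\int|\partial_x\phi|^2dt}\,\mathcal W$ equals $(2\pi\sqrt\beta)^{-1}\prod_{k=1}^N|2\sin\pi k\tau|^{-2}$ times the law, under $dc\otimes\P$, of the projection of $(c+X)/\sqrt{2\pi}$ on $E$. The product of this constant with the one in Lemma \ref{hill} equals $\ZF$ in the odd case. In the even case it tends to $\ZF$ as $N\to\infty$.

Let $\kappa=\gamma\sqrt{2\pi}$. For $h\in C(\R/\Z)$ and $g\in E$ set $m=e^{h+\kappa P\phi}$ and $w(\phi)=\kappa^{-1}Pm-\kappa g$, so that $w'=PmP\ge0$. Define
\[
\mathbf H(h,g)=-\tfrac12\triangle_E+\tfrac12|\partial_x\phi|^2+\tfrac12|w|^2+q(\partial_x+w'),\qquad
Z_\beta(h,g)=\Tr e^{-\beta(\mathbf H(h,g)+\bar\phi^2)} .
\]

\begin{lemma}\label{holder}
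Let $h,g$ be continuous on $\T$, with $g_t:=g(\cdot,t)\in E$. There is a continuous centered Gaussian process $Y(t)$, whose law depends only on $\beta$, such that
\[
\int_{-1}^1\E\big[W_\e(m)e^{\langle g,Pm\rangle}\big]dc\le Ce^{\kappa^2\|g\|_2^2/2}\ \E\exp\Big(\frac1\beta\int_0^\beta\ln Z_\beta\big(h_t+\gamma Y(t),g_t\big)\,dt\Big),
\]
where $m=e^{h+\gamma(c+X^\e)}$ and $C$ depends only on $\tau$.
\end{lemma}

\noindent{\it Proof.} Suppose first that $h_t,g_t$ take values $h_j,g_j$ on $k$ time intervals of length $\beta/k$. Multiply the operators $e^{-\frac\beta k(\mathbf H(h_j,g_j)+\bar\phi^2)}$ in chronological order. Compose with the unitary induced by $\mathsf T$ and, in the odd case, with $\Gamma$. By the Feynman--Kac formula and Lemma \ref{hill}, the modulus of the trace is
\[
e^{-\kappa^2\|g\|_2^2/2}\int_\R\E\Big[W_\e(m)e^{\langle g,Pm\rangle}e^{-\frac1{2\pi}\int_0^\beta(c+\bar X(t))^2dt}\Big]dc
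\]
times a constant which is bounded above and below uniformly in $N$. Here $\bar X(t)$ is the horizontal mean of $X$, and we have used that the phase is constant. By H\"older's inequality for traces, this modulus is at most $\prod_jZ_\beta(h_j,g_j)^{1/k}$. We pass to continuous $h,g$ by Fatou's lemma, $Z_\beta$ being continuous by the Feynman--Kac formula.

The last exponential equals $e^{-\beta c^2/2\pi}e^{-\int\bar X^2/2\pi}$. Its second factor replaces the law of $\bar X$ by a multiple of a centered Gaussian law with smaller covariance. Adding an independent Gaussian process $Y$ restores the law of $\bar X$. So it suffices to apply the bound to $h+\gamma Y$ and to average over $Y$.\qed

\subsection{The Witten index}
For $\delta\in[0,1]$ and $a\in\{0,1\}$ consider the vector field
\begin{equation}\label{B}
B(\phi)=\partial_x\phi+w(\phi)+\delta\bar\phi+a\tanh\bar\phi .
\end{equation}
Then $B'-\partial_x=PmP+(\delta+a\cosh^{-2}\bar\phi)\,p$ is symmetric and nonnegative. Define
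\[
\varpi_B=|\mathcal F_{\rm odd}(B'-\partial_x)|\,e^{-\frac12\int_0^\beta|B|^2dt}\,\mathcal W,\qquad\Xi=\int_0^\beta\bar B\,dt .
\]

\begin{proposition}{\bf (The index as a probability measure)}\label{index}
Assume that ${\rm Re}\,\tau=0$, or that $h$ and $g$ are constant. If $\delta>0$, then $\varpi_B$ is a probability measure under which $\Xi$ is a centered Gaussian variable of variance $\beta$.
\end{proposition}

\noindent{\it Proof.} In this proof constants may depend on $\e,N,h,g$, but not on $\delta$. Let $w_0=\kappa^{-1}Pm$ and $\mathsf L=\partial_x+\delta p$. Since $m>0$ and $E$ has finite dimension, $|w_0|+\|w_0'\|\le C\bar w_0$. We have $\phi=\mathsf L^{-1}(B-w_0+O(1))$, $\|\mathsf L^{-1}\|\le1/\delta$, and $\langle w_0,\mathsf L^{-1}w_0\rangle=\bar w_0^2/\delta$ by antisymmetry of $\partial_x$. As $ue^{\kappa u}$ is bounded from below,
\[
-C\le\langle\phi,w_0\rangle\le\delta^{-1}\big(C(1+|B|)\,\bar w_0-\bar w_0^2\big).
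\]
It follows that
\begin{equation}\label{coerc}
\bar w_0+\|B'\|+\delta|\phi|\le C(1+|B|).
\end{equation}
The same bound holds uniformly along the linear homotopy from $B$ to $\mathsf L\phi$. Along this homotopy the potential of $\mathbf H_B$ is at least $\delta^2|\phi|^2/C-C$. So $e^{-\beta\mathbf H_B}$ is trace class, and the Feynman--Kac expression of $\Tr(\Gamma\mathsf Te^{-\beta\mathbf H_B})$ varies continuously, by dominated convergence.

The operator $\cQ_B$ anticommutes with $\Gamma$ and, under our assumption, commutes with $\mathsf T$. Hence only its kernel contributes to this trace. The trace is thus an integer if ${\rm Re}\,\tau=0$. If $h,g$ are constant, it is a trigonometric polynomial in ${\rm Re}\,\tau$ with integer coefficients. In both cases it is constant along the homotopy. For the field $\mathsf L\phi$ we have a supersymmetric harmonic oscillator, whose kernel has dimension one. So the trace has modulus $1$. By Lemma \ref{hill} the Feynman--Kac integrand has constant phase, and therefore $\varpi_B[1]=1$.

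Adding a real constant $u$ to $B$ amounts to changing $g$, and it multiplies $\varpi_B$ by $e^{-u\Xi-\beta u^2/2}$. Hence $\varpi_B[e^{-u\Xi}]=e^{\beta u^2/2}$ for all $u$.\qed

\subsection{Proof of Theorem \ref{th:dom} and Proposition \ref{decay}}
The following deterministic inequality, proved in Appendix \ref{app}, compares a trace with a supertrace. What matters is that the exponent of $|m|$ is less than $2$.

\begin{lemma}{\bf (Change of spin structure)}\label{ratio}
Let $\tau=i\beta$ and $\fm=PmP+\lambda(t)p$, where $m\ge0$ is a bounded function on $\T$ and $0<\lambda\le1$. Let $\bar\lambda$ be the mean of $\lambda$. Then
\[
|\mathcal F_{\rm even}(\fm)|\le C\,\bar\lambda^{-1}e^{C|m|^{3/2}}\,|\mathcal F_{\rm odd}(\fm)|,\qquad C=C(\beta,\rho).
\]
\end{lemma}

\noindent{\it Proof of Theorem \ref{th:dom}.} We may replace each $g_t$ by its projection on $E$. By Lemma \ref{holder} it suffices to prove that, for $h\in C(\R/\Z)$ and $g\in E$,
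\begin{equation}\label{trace}
Z_\beta(h,g)\le Ce^{C\bar g^2},\qquad C=C(\gamma,\beta,\rho).
\end{equation}
Define $\widetilde\cQ_B$ like $\cQ_B$, with $(\psi,\chi)$ replaced by $(\chi,-\psi)$. In the square, this transposes $B'$. As $w'$ is symmetric and $\partial_x$ is antisymmetric,
\[
\mathbf H(h,g)=\tfrac14\cQ_{w+\partial_x\phi}^2+\tfrac14\widetilde\cQ_{w-\partial_x\phi}^2 .
\]
Note that this identity does not require $h$ or $g$ to be translation invariant. Take $\delta=0$ and $a=1$ in \eqref{B}. Then $\cQ_B-\cQ_{w+\partial_x\phi}$ has norm at most $1$, so $\mathbf H(h,g)\ge\frac14(\mathbf H_B-1)$. With $\beta'=\beta/4$, the min-max principle and the Feynman--Kac formula on $\T_{i\beta'}$ give
\[
Z_\beta(h,g)\le C\Tr e^{-\beta'(\mathbf H_B+4\bar\phi^2)}\le C\int|\mathcal F_{\rm even}(B'-\partial_x)|\,e^{-\int_0^{\beta'}(\frac12|B|^2+4\bar\phi^2)dt}\,d\mathcal W .
\]
We apply Lemma \ref{ratio} with $\lambda=\cosh^{-2}\bar\phi\ge e^{-2|\bar\phi|}$. By Jensen's inequality $\bar\lambda^{-1}\le Ce^{\int\bar\phi^2dt}$. Therefore
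\[
Z_\beta(h,g)\le C\,\varpi_B\big[e^{C|m|^{3/2}}\big].
\]
Letting $\delta\to0$ in Proposition \ref{index}, Fatou's lemma gives $\varpi_B[e^{u\Xi}]\le e^{\beta'u^2/2}$ for all real $u$. Since $\bar B=\kappa^{-1}\bar m-\kappa\bar g+\tanh\bar\phi$, we also have $|m|\le\kappa\Xi+C(1+|\bar g|)$. The Gaussian tail of $\Xi$ now yields \eqref{trace}.\qed

\medskip
\noindent{\it Proof of Proposition \ref{decay}.} We first obtain some exponential decay, at a rate which does not depend on the torus. Fix $\beta_1\in\,]0,\beta]$ and work on $\T_{i\beta_1}$, in the even case and without insertion, with $h_0$ in a bounded subset of $C^1$. Let $c_0\ge1$ and $K=e^{\gamma c_0}$. By \eqref{dom} and Lemma \ref{good}, the event $\{|m|>c_0\}\cup\cG_K^c$ has $\nu_{\e,c_0}$-measure at most $Ce^{-\eta\gamma c_0}$. On its complement $|M_\e|\le Cc_0e^{-\gamma c_0}$. By the Cauchy--Schwarz inequality, \eqref{split}, Proposition \ref{weight} and Lemma \ref{small}, the complement has measure at most
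\[
C\exp\big(Ce^{5\gamma c_0}-e^{7\gamma c_0}/C\big),
\]
where we used $4/\gamma^2>8$. Hence $\nu_{\e,c_0}[1]\le Ce^{-\eta\gamma c_0}$. By \eqref{dom} this also holds for $c_0\le1$. The constant $C$ depends on $\beta_1$, but $\eta$ depends only on $\gamma$.

Let $h_0$ depend on $x$ only. The Feynman--Kac formula bounds $Z_{\beta_1}$ by a Gaussian average of these masses. Moreover $Z_\beta\le Z_{\beta_1}^{\beta/\beta_1}$. Therefore, for all real $c$,
\begin{equation}\label{thin}
Z_\beta\big(h_0+\tfrac{\gamma^2}2\ln\e+\gamma c,\,0\big)\le C_{\beta_1}e^{-\eta\gamma c\beta/\beta_1}.
\end{equation}
Here we used that $G_\e(0)=\ln(1/\e)+O(1)$ on every torus.

Return to $\T_\tau$ and its insertions. Choose an interval $I\subset[0,\beta]$ whose horizontal circles stay away from the $z_i$. For $t\in I$ the functions $H_{\e,0}(\cdot,t)$ are bounded in $C^1$. In Lemma \ref{holder}, use \eqref{thin} for $t\in I$ and \eqref{trace} for the other times. Since $\int_IY$ is Gaussian, we get $\nu_{\e,c_0}[1]\le C_{\beta_1}e^{-\eta\gamma c_0|I|/\beta_1}$. It remains to take $\beta_1$ small.\qed

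\section{The case $Q<2$}
When $Q<2$ the free field has points of thickness larger than $Q$. Gaussian domination shows that the interacting field avoids them.

\begin{theorem}{\bf (Vanishing of the density)}\label{th:super}
Let $2-\sqrt2<\gamma<\sqrt2$, and suppose that there is no insertion. For every spin structure, $W_\e(\mu e^{\gamma c}M_\e)$ tends to $0$ in $dc\otimes\P$-measure on each set $|c-c_0|\le1$.
\end{theorem}

\noindent{\it Proof.} Cover $\T$ with $O(4^n)$ balls of radius $2^{-n}$. To each ball attach a smooth function $g\ge0$ with $\|g\|_2\le C$, equal to $2^n$ on the doubled ball. Let $\Omega_{n,\e}$ be the event that $\langle g,Pm\rangle\le3n$ for all these functions. By Theorem \ref{th:dom}, $\nu_{\e,c_0}(\Omega_{n,\e}^c)\le C4^ne^{-3n}$. Hence
\[
\limsup_{\e\to0}\int_{c_0-1}^{c_0+1}\E[W_\e\wedge1]\,dc\le C4^ne^{-3n}+2\,\P\Big(\sup_z2^nM\big(B(z,2^{-n})\big)\le C_{c_0}n\Big).
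\]
Choose $\alpha\in\,]Q,2[$. Almost surely there is a point $z$ with $M(B(z,r))=r^{2+\gamma^2/2-\gamma\alpha+o(1)}$ as $r\to0$, see \cite[Section 4]{RV}. At this point $2^nM(B(z,2^{-n}))=2^{n\gamma(\alpha-Q)+o(n)}$. So the right-hand side tends to $0$ as $n\to\infty$.\qed

\section{The odd spin structure: law of the total mass and a conjecture}
In the odd case the fermionic zero modes make the integral over $c$ converge without any insertion.

\begin{theorem}{\bf (Partition function and law of the mass)}\label{th:odd}
Consider the odd spin structure, without insertion. For all $\gamma,\mu>0$, all $\tau$ and $\e\in\,]0,1]$, and every bounded measurable $f$,
\begin{equation}\label{half}
\ZF(\tau)\int_\R\E\big[f(|m|)\,W_\e(m)\big]\,dc=\frac1{2\pi\gamma\sqrt\beta}\int_0^\infty f(y)\,e^{-\frac{y^2}{4\pi\gamma^2\beta}}\,dy,\qquad m=\mu e^{\gamma c}M_\e .
\end{equation}
If $\gamma<2-\sqrt2$, the conclusions of Theorems \ref{th:main} and \ref{th:mod} hold in this case too, and \eqref{half} holds in the limit. In particular $\Pi_{\gamma,\mu}(\tau,1)=\frac12$. Under the normalized measure, the total mass is the absolute value of a centered Gaussian variable of variance $2\pi\gamma^2\,{\rm Im}(\tau)$.
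\end{theorem}

\noindent{\it Proof.} In \eqref{B} take $a=0$, $g=0$ and $h=\ln\mu-\gamma^2v_\e/2$. Then $\langle\partial_x\phi,w\rangle=\kappa^{-2}\int\partial_xm\,dx=0$, so $|B|^2=|\partial_x\phi|^2+|w+\delta\bar\phi|^2$. For $\delta=0$, the measure $\varpi_B$ is therefore the image of $\ZF W_\e(m)\,dc\otimes\P$, and $\Xi=|m|/\kappa$.

We let $\delta\to0$ in Proposition \ref{index}, at fixed $\e$, after testing against a continuous function of $\Xi=|m|/\kappa+\delta\int\bar\phi\,dt$ with compact support in $]0,\infty[$. On this support $|m|\ge y_0$, for some $y_0>0$ independent of $\delta$. This is clear if $\int\bar\phi\,dt\le0$, and otherwise $|m|\ge\beta e^h$ by Jensen's inequality. By \eqref{coerc}, the density of $\varpi_B$ with respect to $\mathcal W$ is at most
\[
Ce^{-\frac14\int|B|^2dt}\le Ce^{-\frac18\int|\partial_x\phi|^2dt-|m|^2/C},
\]
uniformly in $\delta$. This bound is integrable on $\{|m|\ge y_0\}$, because $dc=d|m|/(\gamma|m|)$ when the other modes are fixed. By dominated convergence, the law of $|m|/\kappa$ at $\delta=0$ is the restriction to $]0,\infty[$ of the centered Gaussian law of variance $\beta$. This is \eqref{half}.

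In the proof of Theorem \ref{th:main}, the assumption $s>0$ served only to control $c\to-\infty$. By \eqref{half}, the event $|m|\le y$ has mass at most $Cy$. By \eqref{dom}, $\nu_{\e,c_0}[|m|]\le Ce^{\gamma c_0}$. So the region $c\le-R$ has mass at most $Cy+Ce^{-\gamma R}/y$, uniformly in $\e$. The rest of the proof applies unchanged. Finally \eqref{half} passes to the limit since $|M_\e|\to|M|$ in probability.\qed

\medskip
For $Q<2$, Theorems \ref{th:super} and \ref{th:odd} show that the regularized measures keep their total mass although their densities vanish. This suggests the following statement, which we do not prove.

\begin{conjecture}
For $2-\sqrt2\le\gamma<\sqrt2$ and under \eqref{seiberg}, the measures \eqref{Pi} converge weakly to a nonzero limit which satisfies Theorem \ref{th:mod}. For $\gamma>2-\sqrt2$ this limit is singular with respect to the free field in every open set.
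\end{conjecture}

\appendix
\section{Proof of Lemma \ref{ratio}}\label{app}
Write $y=1+|m|$ and $\fm=\fa^*\fa$ with $\fa f=(\sqrt m\,Pf,\sqrt\lambda\,pf)$. All spinors are periodic here. Set $A=\fa S\fa^*$ and $A_\pm=\fa D_{\pm\pi}^{-1}\fa^*$. The product $\prod_k|\cot\pi k\tau|$ converges. By Lemma \ref{hill} it is therefore enough to prove that
\begin{equation}\label{two}
|{\det}_2(1+A_+)|\le e^{Cy^{3/2}}\,|{\det}_2(1+A)|\qquad\text{and}\qquad
\big|\det\big(\Psi^*(1+A)^{-1}\Psi\big)\big|^{1/2}\ge\frac{\bar\lambda}{Cy}.
\end{equation}

\medskip
\noindent{\it The first inequality.} Multiplication by $e^{2\pi it/\beta}$ commutes with $\fa$ and conjugates $D_\pi$ to $D_{-\pi}$. So $A_+$ and $A_-$ have the same determinant. Apply \eqref{det2} with $Y_\pm=(1+A)^{-1}(A_\pm-A)$ and multiply the two identities. This gives
\[
2\ln\Big|\frac{{\det}_2(1+A_+)}{{\det}_2(1+A)}\Big|\le\|A_++A_--2A\|_{\Sp_1}+C\sum_\pm\|A_\pm-A\|_{\Sp_{3/2}}^{3/2}.
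\]
A normalized plane wave $e_\xi$, with $\xi=(k,\omega)$, satisfies $\|\fa e_\xi\|^2\le Cy$. Hence any Fourier multiplier $\Phi$ satisfies $\|\fa\Phi\fa^*\|_{\Sp_1}\le Cy\sum_\xi|\Phi(\xi)|$. The symbol of $D_\pi^{-1}+D_{-\pi}^{-1}-2S$ is $O((1+|\xi|)^{-3})$, so the first term is at most $Cy$.

Up to a summable error, the entries of the symbol of $D_{\pm\pi}^{-1}-S$ are linear combinations of $(k+i\omega)^{-2}$ and $(k-i\omega)^{-2}$. These are summable on the line $k=0$, which takes care of the terms containing $\sqrt\lambda\,p$. It remains to bound $\sqrt m\,P^2\Phi\sqrt m$ in $\Sp_{3/2}$, where $\Phi$ has symbol $(k\pm i\omega)^{-2}$ for $\xi\ne0$.

By elliptic regularity the kernel of $\Phi$ is smooth away from $0$. Near $0$ it is a multiple of $\bar z/z$ or $z/\bar z$, plus a smooth function. On a bounded subset of $\C$ it is thus a finite sum of translates of functions $\varphi$ with $|\nabla^j\varphi(z)|\le C|z|^{-j}$ for $j\le2$. For such $\varphi$, multiplication of integral kernels by $\varphi(z-z')$ is bounded on $\Sp_p(L^2(\R^2))$ for $1<p<\infty$, by \cite[Theorem A]{CGPT}. Translating $\varphi$ does not change the norm of this map. We apply it to the rank one kernel $\sqrt{m(z)m(z')}$, of norm $|m|$. Finally, $P^2$ integrates horizontal translates of the kernel of $\Phi$ against a measure of bounded total variation. We obtain $\|A_\pm-A\|_{\Sp_{3/2}}\le Cy$, as required.

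\medskip
\noindent{\it The second inequality.} Let $v$ be a constant spinor of unit $L^2$ norm and let $u=(0,\sqrt\lambda\,v)$. Then $\|u\|^2=\langle u,\Psi v\rangle=\bar\lambda$. The function $S\fa^*u=S(\lambda v)$ depends on $t$ only. It is bounded by $C\bar\lambda$, since $\partial_t^{-1}$ has a bounded kernel. Hence $\|Au\|^2\le Cy\bar\lambda^2$, and
\[
\bar\lambda^2=\big|\big\langle(1-A)u,(1+A)^{-1}\Psi v\big\rangle\big|^2\le Cy\bar\lambda\,\|(1+A)^{-1}\Psi v\|^2 .
\]
By \eqref{re}, both eigenvalues of $\Psi^*(1+A)^{-1}\Psi$ have real part at least $\bar\lambda/(Cy)$. This completes the proof of \eqref{two}.\qed

\end{document}
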